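\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathcal B}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\XX}{\mathfrak X}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\norm}[1]{\lVert #1\rVert}
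\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tens}{\widehat{\otimes}_{\pi}}
\numberwithin{equation}{section}

\title[A reflexive algebra of operators]{A Banach space whose algebra of bounded operators is reflexive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct an infinite-dimensional Banach space $X$, real or complex, for which the space $\B(X)$ of all bounded operators is reflexive. This settles a question left open by the work of Ruckle, Holub and Kalton in the early 1970s, and shows that Grothendieck's duality $\Kc(X)^{**}=\B(X)$ can collapse to $\Kc(X)^{**}=\Kc(X)$ when the approximation property is dropped. The example lies in a reflexive space whose infinite-dimensional subspaces $Y$ obey a dichotomy: $\B(Y)$ has codimension one in its bidual if $Y$ has the compact approximation property, and is reflexive otherwise. The construction combines a square sum of recursively defined seminorms with the entropy method of Odell and Schlumprecht.
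\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since Grothendieck's memoir \cite{Gro}, finite rank approximation has been studied together with the duality theory of spaces of operators. Let $\B(X)$ and $\Kc(X)$ denote the bounded and the compact operators on a Banach space $X$, and let $\tau$ be the topology of uniform convergence on compact sets. The space $X$ has the \emph{approximation property} (AP) if $\Id_X$ is in the $\tau$-closure of the finite rank operators. It has the \emph{compact approximation property} (CAP) if $\Id_X$ is in the $\tau$-closure of $\Kc(X)$. Enflo \cite{Enflo} showed that these properties can fail; see \cite{Casazza} for a survey.

For a reflexive space with AP, Grothendieck's theory gives the isometric identifications
\begin{equation}\label{eq:duality}
 \Kc(X)^*=X\tens X^*,\qquad \Kc(X)^{**}=\B(X).
\end{equation}
They explain why the approximating operators on such a space can be taken to be contractions. Two hypotheses are involved, one geometric and one of approximation. Sun, Wei, Xu and Zhang \cite{SWXZ} recently proved that the geometric hypothesis cannot be replaced by mere duality: a dual space with AP may admit no uniformly bounded approximation at all (see also \cite{Ma}). The present paper is about the other hypothesis. We ask how much of \eqref{eq:duality} survives for a reflexive space without AP.

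The simplest consequence of \eqref{eq:duality} is that $\B(X)$ is not reflexive when $X$ is infinite-dimensional and has AP. Indeed, $X$ embeds in $\B(X)$, and $\Id_X$ belongs to $\Kc(X)^{**}\setminus\Kc(X)$ if $X$ is reflexive. More generally, for reflexive spaces $E$ and $F$ with AP, Ruckle \cite{Ruckle} and Holub \cite{Holub} showed that $\B(E,F)$ is reflexive exactly when all operators from $E$ to $F$ are compact. Holub showed that this is also equivalent to all of them attaining their norms. Kalton \cite{Kalton} proved that compactness of all operators is sufficient without any approximation hypothesis. In the converse direction, AP has been weakened to various forms of CAP \cite{GS,DJM}, but it has not been removed. This leaves three questions.
\begin{enumerate}[label=(Q\arabic*),ref=Q\arabic*,leftmargin=*]
 \item\label{q:one} If $\B(X)$ is reflexive, must $X$ be finite-dimensional?
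 \item\label{q:two} If $\B(E,F)$ is reflexive, must every operator from $E$ to $F$ be compact?
 \item\label{q:three} If $\B(E,F)$ is reflexive, must every operator from $E$ to $F$ attain its norm?
\end{enumerate}

All three have negative answers. Our first main result answers \eqref{q:one} and \eqref{q:two}; the answer to \eqref{q:three} is Corollary~\ref{cor:norm}.

\begin{theorem}\label{thm:main}
Over each of the fields $\R$ and $\C$, there is an infinite-dimensional separable Banach space $X$ such that $\B(X)$ is reflexive. In particular, $\Kc(X)$ and $X\tens X^*$ are reflexive.
\end{theorem}

The space $X$ is found inside a larger space, in which CAP is the only obstruction to the reflexivity of the algebra of operators. This is our second main result.

\begin{theorem}\label{thm:dichotomy}
Over each of the fields $\R$ and $\C$, there is a separable reflexive space $\XX$, containing the spaces $\ell_\infty^n$ uniformly, such that for every infinite-dimensional closed subspace $Y\subset\XX$,
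\[
 \dim\bigl(\B(Y)^{**}/\B(Y)\bigr)=
 \begin{cases}
 1,&\text{if $Y$ has CAP},\\
 0,&\text{if $Y$ fails CAP}.
 \end{cases}
\]
\end{theorem}

Both cases occur. The first gives a space with a Schauder basis whose algebra of operators is quasi-reflexive of order one, which by \eqref{eq:duality} is the least possible order for such a space.

To prove these theorems we arrange that every operator from a subspace of $\XX$ into $\XX$ is a compact perturbation of a multiple of the inclusion. The first space on which every operator is scalar-plus-compact is due to Argyros and Haydon \cite{AH}; it is an $\mathcal L_\infty$-space and so is not reflexive. Argyros and Motakis \cite{AM} built a reflexive space in whose subspaces the product of any three strictly singular operators is compact, but noncompact strictly singular operators remain. Motakis and Pelczar-Barwacz \cite{MPB} showed that the quotient $\B(X)/\Kc(X)$ can be reflexive and infinite-dimensional. None of these spaces has a reflexive algebra of operators, since they all have bases. What we need is a reflexive space with few operators that also has room for Szankowski's subspaces without CAP \cite{Sz}.

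Our strategy is as follows. The norm of $\XX$ is the $\ell_2$-sum of a sequence of seminorms $w_r$. Each is defined by functionals assembled from the functionals of the others. Square sums have been used in implicitly defined norms before, for instance in \cite{OS95}. Here they attach to every vector a profile $w(x)\in\ell_2$, and all estimates reduce to almost orthogonality in Hilbert space. Given an operator that is not scalar-plus-compact, we first detect it by functionals that each belong to a single seminorm. This step uses Schlumprecht's space \cite{Schl} and the entropy argument from the solution of the distortion problem by Odell and Schlumprecht \cite{OS94}. We then use the coding technique of Maurey and Rosenthal \cite{MR}, as developed by Gowers and Maurey \cite{GM}, to multiply the detected quantity by $10/3$. As in \cite{SWXZ}, where the mechanism is a tensor power, a fixed gain is then iterated until it exceeds every bound.

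Section~\ref{sec:prelim} contains the facts about operator spaces and about $\ell_2$ that we need. In Section~\ref{sec:construction} we construct $\XX$ and describe the operators on its subspaces. Section~\ref{sec:reflexive} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:dichotomy}.

\medskip
\noindent\textbf{Notation:} We write $\K$ for $\R$ or $\C$, and $\N=\{1,2,\dots\}$. For nonzero finitely supported sequences, $x<y$ means $\max\supp x<\min\supp y$, and a \emph{block sequence} is a sequence $x_1<x_2<\cdots$. The restriction of $x$ to an interval $I\subset\N$ is $Ix$. Products and inequalities of real sequences are coordinatewise. For $w\in\ell_2$, the restrictions to $[1,R]$ and $(R,\infty)$ are $w^{\le R}$ and $w^{>R}$. A \emph{label} is a finitely supported nonnegative sequence.

\section{Preliminaries}\label{sec:prelim}

\subsection{Compact approximation}
We use two known results on CAP. The first follows from a theorem of Feder and Saphar.

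\begin{lemma}\label{lem:bidual}
Let $Y$ be reflexive. The inclusion $\Kc(Y)\subset\B(Y)$ extends to an isometry from $\Kc(Y)^{**}$ onto the $\tau$-closure of $\Kc(Y)$ in $\B(Y)$.
\end{lemma}
\begin{proof}
By \cite[Theorem 1]{FS}, the map $q:Y\tens Y^*\to\Kc(Y)^*$ given by $q(y\otimes f)(T)=f(Ty)$ is a quotient map. Hence $q^*$ is an isometry of $\Kc(Y)^{**}$ onto $(\ker q)^\perp$, which is the weak$^*$ closure of $\Kc(Y)$ in $\B(Y)=(Y\tens Y^*)^*$. It is the identity on $\Kc(Y)$. The weak$^*$ topology and $\tau$ have the same continuous linear functionals \cite[Proposition 1.e.3]{LT1}, so a linear subspace has the same closure in both.
\end{proof}

The second is a special case of Szankowski's theorem \cite{Sz}; see \cite[Theorem 1.g.6]{LT2}. It holds over both scalar fields.

\begin{proposition}\label{prop:sz}
A Banach space that contains the spaces $\ell_\infty^n$ uniformly has a closed subspace without CAP.
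\end{proposition}

\subsection{Almost orthogonal labels}

\begin{lemma}\label{lem:bessel}
Let $(u_r)$ be labels, indexed by a subset of $\N$, with $\norm{u_r}_2\le1$ and $\ip{u_r}{u_s}\le2^{-s}$ for $r<s$. Then $\sum_r\ip{u_r}{w}^2\le4\norm w_2^2$ for every real $w\in\ell_2$.
\end{lemma}
\begin{proof}
The $r$th row of the Gram matrix has sum at most $1+r2^{-r}\le2$. By Schur's test, this matrix has norm at most $2$.
\end{proof}

Put $n_j=4^{j^2}$ and, for nonnegative $w\in\ell_2$,
\[
 \rho_j(w)=\sup\bigl\{\ip{n_j^{-1/2}\one_A}{w}:\ \abs A\le n_j\bigr\}.
\]
Each $\rho_j$ is monotone and subadditive. Two of the labels appearing here, with indices $j<j'$, have inner product at most $(n_j/n_{j'})^{1/2}\le2^{-j'}$. So Lemma~\ref{lem:bessel} gives
\begin{equation}\label{eq:rho}
 \sum_j\rho_j(w)^2\le4\norm w_2^2.
\end{equation}

\subsection{Flat labels}
The two lemmas of this subsection are variants of arguments from \cite{Schl} and \cite{OS94}. We prove them in the form needed later. Let $\varphi(n)=\log_2(n+1)$. Schlumprecht's norm \cite{Schl} is the $1$-unconditional norm on finitely supported real sequences that satisfies
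\[
 \norm\xi_S=\max\Bigl\{\norm\xi_\infty,\ \sup_{n\ge2}\frac{\norm\xi_{(n)}}{\varphi(n)}\Bigr\},
 \qquad
 \norm\xi_{(n)}=\sup_{I_1<\dots<I_n}\sum_{k=1}^n\norm{I_k\xi}_S,
\]
where the $I_k$ are successive intervals. The norms $\norm\cdot_{(n)}$ increase with $n$ and lie between $\norm\cdot_S$ and $\norm\cdot_1$.

\begin{definition}
A label $u$ is \emph{$p$-flat} if $u^2\le\xi\zeta$ for some labels $\xi,\zeta$ with $\norm\xi_{(p)}\le1$ and $\norm\zeta_{S^*}\le1$. A sequence of labels $u_1<\dots<u_k$ is \emph{rapid} if $u_1$ is $1$-flat and $u_l$ is $2^{\max\supp u_{l-1}}$-flat for $l\ge2$.
\end{definition}

We may take $\xi$ and $\zeta$ with the same support as $u$. If $u$ is $p$-flat, then $\norm u_2\le1$, and every label below $u$ is $p'$-flat for all $p'\le p$. Subsequences of rapid sequences are rapid.

\begin{lemma}\label{lem:orth}
There is an increasing sequence $(m_r)$ of powers of $4$, with $m_r\ge4^r$, having the following property. Let $r<s$, and let $(u_l)$ and $(u_k')$ be rapid sequences of lengths at most $m_r$ and $m_s$ respectively. If every $u_l$ is $m_s$-flat, then
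\[
 \Bigl\langle m_r^{-1/2}\sum_lu_l,\ m_s^{-1/2}\sum_ku_k'\Bigr\rangle\le2^{-s}.
\]
\end{lemma}
\begin{proof}
Let $\Psi(m)$ be the supremum of $\norm{\xi_1+\dots+\xi_k}_S$ over all $k\le m$ and all labels $\xi_1<\dots<\xi_k$ such that $\norm{\xi_l}_S\le1$ for all $l$, and $\norm{\xi_l}_{(n)}\le1$ whenever $l\ge2$ and $n\le2^{\max\supp\xi_{l-1}}$. We first show that $\gamma=\limsup\Psi(m)/m$ is zero. Clearly $\gamma\le1$.

Let $\xi$ be such a sum and let $n\ge2$. Let $l_0$ be the largest index for which $l_0=1$ or $2^{\max\supp\xi_{l_0-1}}<n$. Then $\norm{\sum_{l<l_0}\xi_l}_1\le\varphi(n)$, $\norm{\xi_{l_0}}_{(n)}\le\varphi(n)$, and $\norm{\xi_l}_{(n)}\le1$ for $l>l_0$. Therefore
\[
 \norm\xi_{(n)}\le2\varphi(n)+m.
\]
Next, given $\varepsilon>0$, choose $C$ with $\Psi(a)\le(\gamma+\varepsilon)a+C$ for all $a\ge0$. An interval contains the supports of some consecutive $\xi_l$ and cuts at most two others. Hence
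\[
 \norm\xi_{(n)}\le(\gamma+\varepsilon)m+n(C+2).
\]
Fix $n_*$. Use the first estimate for $n>n_*$ and the second for $n\le n_*$, and let $m\to\infty$. We obtain $\gamma\le\max\{1/\varphi(n_*),(\gamma+\varepsilon)/\varphi(2)\}$. Since $\varphi(2)>1$ and $n_*,\varepsilon$ are arbitrary, $\gamma=0$.

Now choose $(m_s)$ so that $m_{s-1}\Psi(m_s)/m_s\le4^{-s}$ for $s\ge2$. Write $u_l^2\le\xi_l\zeta_l$ and $(u'_k)^2\le\xi'_k\zeta'_k$, where $\norm{\xi_l}_{(m_s)}\le1$ and the $\xi_k'$ are as in the definition of $\Psi$. By the Cauchy--Schwarz inequality, the square of the inner product in the statement is at most
\[
 \Bigl\langle\frac1{m_r}\sum_l\xi_l,\sum_k\zeta_k'\Bigr\rangle
 \Bigl\langle\frac1{m_s}\sum_k\xi_k',\sum_l\zeta_l\Bigr\rangle
 \le1\cdot\frac{m_r\Psi(m_s)}{m_s}\le4^{-s}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:flat}
Given $p\ge2$ and $\varepsilon>0$, there is $K\in\N$ with the following property. For all labels $u_1<\dots<u_{p^K}$ of $\ell_2$-norm one, there are a set $F\subset\{1,\dots,p^K\}$, whose cardinality is a power of $p$, and a set $A\subset\N$ such that $u=\abs F^{-1/2}\sum_{i\in F}u_i$ satisfies
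\[
 \norm{u-\one_Au}_2\le\varepsilon\qquad\text{and}\qquad\tfrac12\one_Au\ \text{ is $p$-flat}.
\]
\end{lemma}
\begin{proof}
For a finitely supported probability vector $\pi$, put
\[
 \mathcal E(\pi)=\max\Bigl\{\sum_s\pi(s)\log\xi(s):\ \xi\ge0,\ \supp\xi=\supp\pi,\ \norm\xi_S\le1\Bigr\},
\]
where sums are over $\supp\pi$. Let $\xi_\pi$ be a maximizer. Differentiating along segments that start at $\xi_\pi$ gives $\norm{\pi/\xi_\pi}_{S^*}\le1$. Suppose that $\pi$ is the mean of probability vectors $\pi_1<\dots<\pi_n$. The norms $\lambda_i$ of the restrictions of $\xi_\pi$ to $\supp\pi_i$ have sum at most $\varphi(n)$. Concavity of the logarithm gives
\begin{equation}\label{eq:entropy}
 \mathcal E(\pi)-\frac1n\sum_i\mathcal E(\pi_i)\le\frac1n\sum_i\log\lambda_i\le\log\varphi(n)-\log n.
\end{equation}

Choose $K$ with $K^{-1}\log\varphi(p^K)\le\varepsilon^2/6$. Divide $\{1,\dots,p^K\}$ into $p$ equal intervals, divide each of these again, and continue down to singletons. For an interval $F$ of this tree put $\pi_F=\abs F^{-1}\sum_{i\in F}u_i^2$. If $F$ has children $F_1,\dots,F_p$, put
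\[
 \Delta(F)=\mathcal E(\pi_F)-\frac1p\sum_k\mathcal E(\pi_{F_k})+\log p.
\]
The means of $\Delta$ over the $K$ levels form a telescoping sum, which is at most $\log\varphi(p^K)$ by \eqref{eq:entropy}. So some $F$ has $\Delta(F)\le\varepsilon^2/6$.

For this $F$ let $\pi=\pi_F=u^2$, $\zeta=\pi/\xi_\pi$ and $\xi=p^{-1}\sum_k\xi_{\pi_{F_k}}$. Then $\norm\xi_S\le1$. Also $\norm\xi_{(p)}\le2$, because two families of $p$ successive intervals have fewer than $2p$ intersecting pairs. The ratio $\theta=\xi/\xi_\pi$ satisfies
\[
 \sum\pi\theta=\ip\xi\zeta\le1,\qquad\sum\pi\log\theta=-\Delta(F).
\]
Hence $\sum\pi(\theta-1-\log\theta)\le\varepsilon^2/6$. The function $\theta-1-\log\theta$ is nonnegative and exceeds $1/6$ when $\theta<1/2$. So the set $A=\{\theta\ge1/2\}$ carries all but at most $\varepsilon^2$ of the mass of $\pi$. On $A$ we have $u^2/4\le(\xi/2)\zeta$, as required.
\end{proof}

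\section{A reflexive space with few operators on every subspace}\label{sec:construction}

This section is devoted to the following theorem, which is the main ingredient of Theorems~\ref{thm:main} and~\ref{thm:dichotomy}.

\begin{theorem}\label{thm:few}
There is a reflexive space $\XX$ with a finite-dimensional decomposition $(E_n)$, where $E_n$ is $2$-isomorphic to $\ell_\infty^n$, such that for every closed subspace $Y\subset\XX$, every operator $T:Y\to\XX$ is the sum of a multiple of the inclusion and a compact operator.
\end{theorem}

\subsection{Main construction}
Fix
\[
 N=10^8,\qquad\mu=10^{-3},\qquad\text{so that }\ \mu\sqrt N=10.
\]
Let $E_n=\ell_\infty^n$, and let $X_{00}$ be the space of finitely supported sequences $(x_n)$ with $x_n\in E_n$. A finitely supported sequence $(f_n)$ with $f_n\in E_n^*$ acts on $X_{00}$ in the usual way. Let $\Qc$ be the countable set of such functionals with rational coordinates. In the complex case, a rational scalar means an element of $\mathbb Q+i\mathbb Q$.

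Call $r\in\N$ \emph{special} if $r\equiv2\pmod3$. Consider the countable set of tuples $(r,f_1,\dots,f_k)$, where $r$ is special, $0\le k<N$, and $f_1<\dots<f_k$ belong to $\Qc$. Choose an injection $\sigma$ from this set into $\N$ such that $\sigma(r,f_1,\dots,f_k)$ exceeds $r$ and, when $k\ge1$, exceeds $\max\supp f_k$. Let $J_r$ be the set of values of $\sigma$ on the tuples that begin with $r$. The sets $J_r$ are disjoint. We say that one value of $\sigma$ \emph{precedes} another if its tuple is an initial segment of the other tuple. Each value is preceded by at most $N$ values.

Suppose that sets $G_s\subset\Qc$ are given for $s\in\N$. We say that $f$ \emph{has label $u$} if $u$ is a rational label and $f=\sum_su(s)g_s$ with $g_s\in G_s$. We say that $f$ \emph{has weight $j$} if it has a label $n_j^{-1/2}\one_A$ with $A\subset(j,\infty)$ and $\abs A\le n_j$.

Let $(G_r)_{r\in\N}$ be the smallest family of subsets of $\Qc$ that contain $0$, are closed under restriction to intervals and under absolutely convex combinations with rational coefficients, and satisfy the following rules.
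\begin{enumerate}[label=(G\arabic*),start=0,leftmargin=*]
 \item If $r=3n$, then $G_r$ contains the rational elements of the unit ball of $E_n^*$.
 \item If $r\equiv1\pmod3$, then $G_r$ contains
 \[
 \mu^2m_r^{-1/2}(f_1+\dots+f_k)
 \]
 whenever $k\le m_r$, the functionals $f_1<\dots<f_k$ have labels $u_1,\dots,u_k$ forming a rapid sequence, and $u_l$ is $m_{\max\supp f_{l-1}}$-flat for $l\ge2$.
 \item If $r$ is special, then $G_r$ contains
 \[
 \mu(f_1+\dots+f_k)
 \]
 whenever $k\le N$, $f_1<\dots<f_k$, and each $f_l$ has weight $j_l=\sigma(r,f_1,\dots,f_{l-1})$.
\end{enumerate}
The functionals listed in these rules, together with their representations, are the \emph{generators} of $G_r$. In (G2) we call $\{j_1,\dots,j_k\}\subset J_r$ the \emph{chain} of the generator. For $x\in X_{00}$ define
\[
 w_r(x)=\sup_{g\in G_r}\abs{g(x)},\qquad w(x)=(w_r(x))_{r\in\N},\qquad\norm x=\norm{w(x)}_2.
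\]
Equivalently, $w_r(x)$ is the supremum of $\abs{g(Ix)}$ over the generators $g$ of $G_r$ and the intervals $I$. Thus $w(x+y)\le w(x)+w(y)$ and $w(Ix)\le w(x)$. If $f$ has label $u$, then
\begin{equation}\label{eq:label}
 \abs{f(Ix)}\le\ip u{w(x)}\le\norm u_2\norm x.
\end{equation}

For nonnegative $w\in\ell_2$, put $w^\sharp(r)=(\sum_{j\in J_r}\rho_j(w)^2)^{1/2}$ if $r$ is special, and $w^\sharp(r)=0$ otherwise. This operation is monotone and subadditive. By \eqref{eq:rho} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:sharp}
 \norm{w^\sharp}_2\le2\norm w_2,\qquad
 \mu\sum_{j\in\Gamma}\rho_j(w)\le10\,w^\sharp(r)\quad\text{for every chain }\Gamma\subset J_r.
\end{equation}

\begin{lemma}\label{lem:finite}
If $x\in E_n$, then $\norm x_\infty\le\norm x\le2\norm x_\infty$.
\end{lemma}
\begin{proof}
The first inequality holds because $w_{3n}(x)=\norm x_\infty$. Let $w^{d}$ be defined like $w(x)$, but using only functionals obtained by at most $d$ nested applications of (G1) and (G2). Then $w^{d}$ increases to $w(x)$, and $\norm{w^0}_2=\norm x_\infty$. In a generator, at most one of the successive terms $f_l$ can be nonzero on $x$. So $w^{d+1}(r)\le\mu^2m_r^{-1/2}\norm{w^d}_2$ for $r\equiv1\pmod3$, and $w^{d+1}(r)\le\mu(w^d)^\sharp(r)$ for special $r$. Consequently
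\[
 \norm{w^{d+1}}_2\le\norm x_\infty+(\mu^2+2\mu)\norm{w^d}_2,
\]
and induction gives $\norm{w^d}_2\le2\norm x_\infty$ for all $d$.
\end{proof}

Thus $\norm\cdot$ is a finite norm on $X_{00}$. Let $\XX$ be the completion. Restrictions to intervals are contractions, so $(E_n)$ is a finite-dimensional decomposition of $\XX$.

\subsection{Basic estimates}
The next lemma says that the profile of a vector supported beyond $R$ is controlled by its part beyond $R$.

\begin{lemma}\label{lem:head}
Let $x\in X_{00}$ be supported in $(R,\infty)$, and put $h=w(x)^{\le R}$ and $t=w(x)^{>R}$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
 \item The restriction of $h$ to the nonspecial indices has $\ell_2$-norm at most $3\mu^2\norm x$.
 \item If $r$ is special, $g$ is a generator of $G_r$ with chain $\Gamma$, and $I$ is an interval, then
 \[
 \abs{g(Ix)}\le\mu h^\sharp(r)+\mu\sum_{j\in\Gamma}\rho_j(t).
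 \]
 \item $\norm x\le22\norm t_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a generator with terms $f_1<\dots<f_k$, let $l_0$ be the first index with $\max\supp f_{l_0}>R$. The earlier terms vanish on $Ix$. If there is no such index, the generator vanishes on $Ix$.

(i) We have $h(3n)=0$ for all $n$. For each $r\le R$ with $r\equiv1\pmod3$, choose a generator $g$ of $G_r$ and an interval $I$. By \eqref{eq:label},
\[
 \abs{g(Ix)}\le\mu^2m_r^{-1/2}\norm x+\mu^2\ip{v_r}{w(x)},\qquad v_r=m_r^{-1/2}\sum_{l>l_0}u_l.
\]
The labels $u_l$ with $l>l_0$ form a rapid sequence and are $m_R$-flat. By Lemma~\ref{lem:orth}, the vectors $v_r$ satisfy the hypothesis of Lemma~\ref{lem:bessel}. Since $\sum_rm_r^{-1}\le1$, taking $\ell_2$-norms in $r$ proves (i).

(ii) Let $u_l$ be the label that witnesses the weight $j_l$ of $f_l$. For $l>l_0$ we have $j_l>\max\supp f_{l-1}>R$, so $\ip{u_l}h=0$. Moreover $\ip{u_{l_0}}h\le h^\sharp(r)$, and $\ip{u_l}t\le\rho_{j_l}(t)$ for all $l$. Now apply \eqref{eq:label}.

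(iii) By (i), (ii) and \eqref{eq:sharp}, $\norm h_2\le3\mu^2\norm x+2\mu\norm h_2+20\norm t_2$. Hence $\norm x\le(3\mu^2+2\mu)\norm x+21\norm t_2$, which gives (iii).
\end{proof}

\begin{lemma}\label{lem:upper}
Every block sequence in the unit ball of $\XX$ has a subsequence $(x_i)$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
 \item There are nonnegative $w_\infty,t_i,e_i\in\ell_2$ with
 \[
 w(x_i)\le w_\infty+t_i+e_i,\qquad\norm{w_\infty}_2\le1,\quad\norm{t_i}_2\le1,\quad\norm{e_i}_2\le2^{-i},
 \]
 where the $t_i$ are supported in successive finite intervals.
 \item If $\abs F\le\min F$, then $\norm{\sum_{i\in F}x_i}\le66\abs F^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Pass to a subsequence along which the profiles converge coordinatewise to some $w_\infty$. Then choose $x_i$ and $q_1<q_2<\cdots$ alternately so that $(w(x_i)-w_\infty)^{\le q_i}$ and $w(x_i)^{>q_{i+1}}$ have norm at most $2^{-i-1}$. Taking for $t_i$ the restriction of $w(x_i)$ to $(q_i,q_{i+1}]$ gives (i).

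We can also arrange that $R_i=\min\supp x_i-1$ satisfies $\norm{w_\infty^{>R_i}}_2\le1/i$. Lemma~\ref{lem:head}(iii) with $R=R_{\min F}$ then gives
\[
 \Bigl\lVert\sum_{i\in F}x_i\Bigr\rVert\le22\Bigl(\frac{\abs F}{\min F}+\abs F^{1/2}+1\Bigr)\le66\abs F^{1/2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:reflexive}
The space $\XX$ is reflexive.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:upper}(ii), no functional can have real part bounded below by a positive constant on a bounded block sequence. So $(E_n)$ is shrinking.

Suppose that a formal series $x=\sum x_n$, $x_n\in E_n$, has bounded partial sums but does not converge. There are $\varepsilon>0$ and arbitrarily late finite intervals $I$ with $\norm{Ix}\ge\varepsilon$. By Lemma~\ref{lem:head}(iii), we can choose such intervals $I_k$ and integers $R_1<R_2<\cdots$ so that $w(I_kx)$ has norm at least $\varepsilon/23$ on $(R_k,R_{k+1}]$. A partial sum $y$ that covers $I_1,\dots,I_k$ satisfies $w(y)\ge w(I_lx)$ for $l\le k$. Hence $\norm y\ge\varepsilon\sqrt k/23$, a contradiction. So $(E_n)$ is also boundedly complete, and $\XX$ is reflexive by James's theorem.
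\end{proof}

\subsection{Proof of Theorem~\ref{thm:few}}
Fix a closed subspace $Y\subset\XX$ and an operator $T:Y\to\XX$.

\begin{definition}
A \emph{test sequence with value $c>0$} is a sequence of pairs $(x_i,f_i)$ with the following properties. The sequence $(x_i)$ is weakly null in the unit ball of $Y$. The $f_i$ are finitely supported functionals of norm at most one with $\min\supp f_i\to\infty$. Finally,
\[
 f_i(x_i)\to0,\qquad f_i(Tx_i)\to c.
\]
The test sequence is \emph{pure} if $f_i\in G_{s_i}$ for some indices $s_i\to\infty$.
\end{definition}

Theorem~\ref{thm:few} rests on two propositions, which are proved in the next two subsections.

\begin{proposition}\label{prop:detect}
If $T$ is not a compact perturbation of a multiple of the inclusion, then there is a pure test sequence.
\end{proposition}

\begin{proposition}\label{prop:amplify}
If there is a pure test sequence with value $c$, then there is one with value $10c/3$.
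\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
The value of a test sequence is at most $\norm T$. By Proposition~\ref{prop:amplify}, there is therefore no pure test sequence, and by Proposition~\ref{prop:detect}, $T$ has the required form. The other assertions are Lemma~\ref{lem:finite} and Proposition~\ref{prop:reflexive}.
\end{proof}

Both proofs use the following reduction. In a test sequence, $(x_i)$ and $(Tx_i)$ are weakly null and $(f_i)$ is weak$^*$ null. After passing to a subsequence, we may assume that $f_1<f_2<\cdots$, that
\[
 \abs{f_i(x_k)}+\abs{f_i(Tx_k)}\le2^{-i-k}\qquad(i\ne k),
\]
and that $\norm{x_i-\hat x_i}\le2^{-i}$ for a block sequence $(\hat x_i)$ in the unit ball which satisfies Lemma~\ref{lem:upper}(ii). We then call the test sequence \emph{prepared}. For a label $\alpha$ with $\norm\alpha_2=1$, write $x_\alpha=\sum\alpha(i)x_i$, and define $\hat x_\alpha$ and $f_\alpha$ in the same way. For a prepared sequence,
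\begin{equation}\label{eq:prepared}
 \norm{x_\alpha-\hat x_\alpha}+\abs{f_\alpha(x_\alpha)}+\abs{f_\alpha(Tx_\alpha)-c}\longrightarrow0
 \qquad\text{as }\min\supp\alpha\to\infty,
\end{equation}
uniformly in $\alpha$. Since $(E_n)$ is shrinking, a bounded sequence of vectors $x_\alpha$ with $\min\supp\alpha\to\infty$ is weakly null.

\subsection{Proof of Proposition~\ref{prop:detect}}
The hypothesis implies that $Y$ is infinite-dimensional. There are four steps.

\medskip
\noindent\textbf{Step 1: A sequence that $T$ moves off its own direction.}
We claim that there are $\delta>0$ and a normalized weakly null sequence $(x_i)$ in $Y$ with $\dist(Tx_i,\K x_i)\ge\delta$. This is a standard argument; compare \cite{GM,AH}. If the claim fails, then every normalized weakly null sequence has a subsequence $(x_i)$ with $Tx_i-\lambda x_i\to0$ for some scalar $\lambda$. Let $(y_i)$ be a second such sequence, with scalar $\lambda'$. By a gliding hump argument, we may pass to a subsequence of $(y_i)$ for which
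\[
 \liminf_i\norm{ax_i+by_i}\ge\max\{\abs a,\abs b\}\qquad(a,b\in\K).
\]
Along a further subsequence, $T(x_i+y_i)-\nu(x_i+y_i)\to0$ for some $\nu$, which forces $\lambda=\nu=\lambda'$. So, for one fixed $\lambda$, the operator $x\mapsto Tx-\lambda x$ sends weakly null sequences to norm null sequences. It is compact because $Y$ is reflexive. This contradicts the hypothesis.

\medskip
\noindent\textbf{Step 2: Successive labels.}
Choose $\phi_i$ in the unit ball of $\XX^*$ with $\phi_i(x_i)=0$ and $\phi_i(Tx_i)=\delta$. Choose $R_i\to\infty$ and finite intervals $I_i\subset(R_i,\infty)$ such that $x_i-I_ix_i\to0$ and $Tx_i-I_iTx_i\to0$. Let $\mathcal L_i$ be the set of functionals $\sum_{s>R_i}a(s)g_s$, where $a$ is a rational label with $\norm a_2\le1$ and each $g_s\in G_s$ is supported in $I_i$. The closure of $\mathcal L_i$ is absolutely convex. For $x$ supported in $I_i$, Lemma~\ref{lem:head}(iii) gives
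\[
 \sup_{f\in\mathcal L_i}\abs{f(x)}=\norm{w(x)^{>R_i}}_2\ge\norm x/22.
\]
By the Hahn--Banach theorem, $I_i\phi_i/22$ belongs to the closure of $\mathcal L_i$. Choose
\[
 f_i=\sum_sa_i(s)g_{i,s}\in\mathcal L_i\qquad\text{with}\qquad\norm{f_i-I_i\phi_i/22}\to0.
\]
Then $(x_i,f_i)$ is a test sequence with value $c=\delta/22$. Passing to a subsequence, we may assume that it is prepared and that $a_1<a_2<\cdots$ and $I_1<I_2<\cdots$.

\medskip
\noindent\textbf{Step 3: Flat labels.}
We construct pairs $(x'_l,f'_l)$ and labels $u_l'$ of $f_l'$ by induction. Let $p$ be a power of $4$ which, if $l\ge2$, exceeds both $2^{\max\supp u'_{l-1}}$ and $m_{\max\supp f'_{l-1}}$. Let $0<\varepsilon_l\le1/l$, and take $K$ from Lemma~\ref{lem:flat} for $p$ and $\varepsilon_l$. Apply that lemma to $p^K$ consecutive labels $a_i/\norm{a_i}_2$ whose indices exceed $p^K$ and all indices used so far. With the resulting sets $F$ and $A$, put $\alpha=\abs F^{-1/2}\one_F$ and
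\[
 x_l'=\frac{x_\alpha}{67},\qquad
 f_l'=\frac1{2\abs F^{1/2}}\sum_{i\in F}\sum_{s\in A}a_i(s)g_{i,s}.
\]
Lemma~\ref{lem:upper}(ii) gives $\norm{\hat x_\alpha}\le66$, so $\norm{x_l'}\le1$. The functional $f_l'$ has the rational $p$-flat label $u_l'=\frac12\abs F^{-1/2}\one_A\sum_{i\in F}a_i$. By \eqref{eq:label}, $\norm{f_l'}\le1$ and $\norm{2f_l'-f_\alpha}\le\varepsilon_l$. By \eqref{eq:prepared}, we can take $\varepsilon_l$ so small and the indices so large that $f_l'(Tx_l')\ne0$; in particular $f_l'$ and $u_l'$ are nonzero. Again by \eqref{eq:prepared}, $(x_l',f_l')$ is a test sequence with value $c/134$.

\medskip
\noindent\textbf{Step 4: A pure sequence.}
Pass to a prepared subsequence of $(x_l',f_l')$. For $r\equiv1\pmod3$, choose a set $F$ with $\abs F=m_r\le\min F$, and put $\alpha=m_r^{-1/2}\one_F$. The choice of $p$ in Step~3 ensures that $\mu^2f'_\alpha$ is a generator of $G_r$. Also $\norm{x'_\alpha}\le67$. As $r\to\infty$, the pairs $(x'_\alpha/67,\mu^2f'_\alpha)$ form a pure test sequence by \eqref{eq:prepared}.\qed

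\subsection{Proof of Proposition~\ref{prop:amplify}}
For $j\in\N$, define $w_r^{[j]}(x)$ like $w_r(x)$, as a supremum over generators and intervals, but omit the generators whose chain contains $j$. Thus $w_r^{[j]}=w_r$ unless $j\in J_r$. The next lemma is the key estimate. An average of length $n_j$ can be chosen so that the early seminorms see it only to order $\mu^2$, except through the weight $j$ itself.

\begin{lemma}\label{lem:key}
Let $(x_i)$ be a block sequence in the unit ball of $\XX$. There is $j_0$ such that for all $j\ge j_0$ and $p\in\N$, there are $R\ge p$ and a set $F\subset(p,\infty)$ with $\abs F=n_j$ for which $z=n_j^{-1/2}\sum_{i\in F}x_i$ is supported in $(R,\infty)$ and
\[
 \norm z\le3,\qquad\norm{w(z)^{>R}}_2\le2,\qquad\norm{w^{[j]}(z)^{\le R}}_2\le14\mu^2.
\]
\end{lemma}
\begin{proof}
Let $\varepsilon=10^{-8}$. Pass to a subsequence as in Lemma~\ref{lem:upper}(i) such that the decreasing rearrangements of the $t_i$ converge coordinatewise to some $b\in\ell_2$. Choose $m$ with $\norm{b^{>m}}_2<\varepsilon$. Let $b_i$ consist of the $m$ largest coordinates of $t_i$, let $d_i$ consist of the next $k_i$ largest, and let $c_i$ be the rest. If $k_i\to\infty$ slowly enough, then, after discarding finitely many indices,
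\[
 t_i=b_i+d_i+c_i,\qquad\norm{d_i}_2\le\varepsilon,\qquad\norm{c_i}_\infty\to0.
\]

\emph{Choice of $j_0$.} If $\abs F=n_j$, then $v=n_j^{-1/2}\sum_{i\in F}b_i$ satisfies $\norm v_2\le1$, $\norm v_\infty\le n_j^{-1/2}$ and $\norm v_1\le mn_j^{1/2}$. Hence $\rho_{j'}(v)\le(n_{j'}/n_j)^{1/2}$ for $j'<j$, and $\rho_{j'}(v)\le m(n_j/n_{j'})^{1/2}$ for $j'>j$. So we can choose $j_0$ such that for $j\ge j_0$ and every such $F$,
\begin{equation}\label{eq:j0}
 \rho_j(v)\le1,\qquad\sum_{j'\ne j}\rho_{j'}(v)\le\varepsilon,\qquad2n_j^{-1/2}\le\varepsilon.
\end{equation}

\emph{Choice of $R$ and $F$.} Fix $j\ge j_0$ and $p$, and write $L=n_j$. Choose $R\ge p$ with $\sqrt L\norm{w_\infty^{>R}}_2\le\varepsilon$. From now on consider only indices $i>p$ so large that $x_i$ and $t_i$ are supported in $(R,\infty)$ and $\sum_i\norm{e_i}_2\le\varepsilon$. Put
\[
 \delta=\frac{\varepsilon}{N\sqrt{LR}},\qquad H_i=\{j':\rho_{j'}(c_i)>\delta\}.
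\]
By \eqref{eq:rho}, $\abs{H_i}\le4\delta^{-2}$. Since $\rho_{j'}(c_i)\le n_{j'}^{1/2}\norm{c_i}_\infty\to0$, each $j'$ lies in only finitely many $H_i$. Pass to an infinite set of indices on which the $H_i$ are disjoint. For $i\ne i'$, draw an arrow from $i$ to $i'$ if an element of $H_{i'}$ precedes an element of $H_i$. At most $4N\delta^{-2}$ arrows leave each index, so the underlying graph has no infinite complete subgraph. By Ramsey's theorem, there is a set $F$ of $L$ indices with no arrows between them. Therefore
\begin{equation}\label{eq:one}
 \text{every chain meets at most one of the sets }H_i,\ i\in F.
\end{equation}

\emph{The estimates.} Let $h=w(z)^{\le R}$, let $v$ be as above, and put
\[
 e=L^{-1/2}\sum_{i\in F}(d_i+e_i)+\sqrt L\,w_\infty^{>R},\qquad
 h'=L^{-1/2}\Bigl(w_\infty+\sum_{i\in F}e_i\Bigr).
\]
Then $\norm e_2\le3\varepsilon$ and $\norm{h'}_2\le\varepsilon$. We have $w(z)^{>R}\le L^{-1/2}\sum_{i\in F}(b_i+c_i)+e$, so $\norm{w(z)^{>R}}_2\le2$. For $i\in F$, let $z^i=z-L^{-1/2}x_i$. Since $L^{-1/2}w(x_i)^{\le R}\le h'$,
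\[
 w(z^i)^{\le R}\le h+h',\qquad
 w(z^i)^{>R}\le v+e+L^{-1/2}\sum_{i'\in F\setminus\{i\}}c_{i'}.
\]

Let $r\le R$ be special, let $g$ be a generator of $G_r$ with chain $\Gamma$, and let $I$ be an interval. By \eqref{eq:one}, there is $i\in F$ such that $\Gamma$ misses $H_{i'}$ for all $i'\in F\setminus\{i\}$. We have $\abs{g(Iz)}\le h'(r)+\abs{g(Iz^i)}$. Applying Lemma~\ref{lem:head}(ii) to $z^i$, and then \eqref{eq:sharp} and \eqref{eq:j0}, we obtain
\begin{equation}\label{eq:key}
 \abs{g(Iz)}\le\mu\one_\Gamma(j)+\mu h^\sharp(r)+\eta(r),
\end{equation}
where
\[
 \eta(r)=h'(r)+\mu(h')^\sharp(r)+\mu\sum_{j'\in J_r\setminus\{j\}}\rho_{j'}(v)+10\,e^\sharp(r)+N\sqrt L\,\delta.
\]
The last term equals $\varepsilon R^{-1/2}$. So the $\ell_2$-norm of $\eta$ over the special indices $r\le R$ is at most
\[
 \varepsilon+2\mu\varepsilon+\mu\varepsilon+60\varepsilon+\varepsilon\le\mu^2.
\]
The first term of \eqref{eq:key} can be nonzero for at most one $r$. Combining \eqref{eq:key} with Lemma~\ref{lem:head}(i) therefore gives
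\[
 \norm h_2\le\mu+2\mu\norm h_2+\mu^2+3\mu^2(\norm h_2+2).
\]
Hence $\norm h_2\le2\mu$ and $\norm z\le3$. Finally, for generators whose chain does not contain $j$, the first term of \eqref{eq:key} is absent. This gives
\[
 \norm{w^{[j]}(z)^{\le R}}_2\le2\mu\norm h_2+\mu^2+3\mu^2\norm z\le14\mu^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:amplify}]
Let $(x_i,f_i)$ be a pure test sequence with value $c$. We may assume that it is prepared and that $f_i\in G_{s_i}$ with $s_1<s_2<\cdots$. By \eqref{eq:label}, $\norm{f_\alpha}\le1$ for every rational label $\alpha$ of norm one. Let $j_0$ be given by Lemma~\ref{lem:key} for $(\hat x_i)$, and fix a special index $r\ge j_0$.

We define $z_k$ and $g_k$ for $k=1,\dots,N$ by induction. Put $j_k=\sigma(r,g_1,\dots,g_{k-1})$, so that $j_k>j_0$. Apply Lemma~\ref{lem:key} with $j=j_k$ and a large $p\ge r$ to obtain $R_k$ and $F_k$. Set
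\[
 z_k=n_{j_k}^{-1/2}\sum_{i\in F_k}\hat x_i,\qquad
 g_k=n_{j_k}^{-1/2}\sum_{i\in F_k}f_i,\qquad t_k=w(z_k)^{>R_k}.
\]
If $p$ is large enough, the following conditions hold.
\begin{enumerate}[label=(\alph*),leftmargin=*]
 \item $s_i>j_k$ for $i\in F_k$, so that $g_k$ has weight $j_k$.
 \item $\abs{g_k(z_k)}\le10^{-5}$, by \eqref{eq:prepared}.
 \item If $k\ge2$, then $F_k$ lies beyond $F_{k-1}$, and both $z_k$ and $g_k$ are supported beyond the supports of $z_{k-1}$ and $g_{k-1}$.
 \item If $k\ge2$, then $R_k>R_{k-1}$ and $\norm{t_{k-1}^{>R_k}}_2\le1/N$.
\end{enumerate}
Let $\alpha=N^{-1/2}\sum_kn_{j_k}^{-1/2}\one_{F_k}$. Then $\norm\alpha_2=1$ and
\[
 z:=\sum_kz_k=\sqrt N\,\hat x_\alpha,\qquad\mu\sum_kg_k=10f_\alpha\in G_r.
\]

We estimate $\norm z$. For $s\ne r$ we have $j_k\notin J_s$, so $w_s(z_k)=w_s^{[j_k]}(z_k)$. By Lemma~\ref{lem:key} and (d),
\begin{equation}\label{eq:other}
 \Bigl(\sum_{s\ne r}w_s(z)^2\Bigr)^{1/2}\le14N\mu^2+\Bigl\lVert\sum_kt_k\Bigr\rVert_2\le1400+2\sqrt N+1.
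\end{equation}

To estimate $w_r(z)$, let $g'=\mu(g_1'+\dots+g'_{k'})$ be a generator of $G_r$ and let $I$ be an interval. Let $l\in\{0,\dots,k'\}$ be the largest integer such that $g_k'=g_k$ for all $k\le l$. There are at most four indices $k$ for which $k\in\{l,l+1\}$ or $Iz_k\notin\{0,z_k\}$. For each of them, $\abs{g'(Iz_k)}\le\norm{z_k}\le3$. For any other $k$ there are two cases.
\begin{itemize}[leftmargin=*]
 \item If $k<l$, then (c) shows that $g_k'=g_k$ is the only term of $g'$ whose support can meet that of $z_k$. By (b), $\abs{g'(Iz_k)}\le10^{-5}\mu=1/N$.
 \item If $k>l+1$, then $j_k$ is not in the chain of $g'$, because $\sigma$ is injective. Since $r\le R_k$, Lemma~\ref{lem:key} gives $\abs{g'(Iz_k)}\le14\mu^2$.
\end{itemize}
Adding up, $w_r(z)\le12+1+1400$. Together with \eqref{eq:other}, this yields $\norm z\le23000$, that is, $\norm{\hat x_\alpha}\le2.3$.

Now let $r\to\infty$ through special indices. Then $\min\supp\alpha\to\infty$. By \eqref{eq:prepared}, eventually $\norm{x_\alpha}\le3$, and the pairs $(x_\alpha/3,\,10f_\alpha)$ form a pure test sequence with value $10c/3$.
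\end{proof}

\section{A reflexive algebra of operators}\label{sec:reflexive}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:dichotomy}}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Let $\XX$ be the space of Theorem~\ref{thm:few}, and let $Y$ be an infinite-dimensional closed subspace. Then $Y$ is reflexive and
\[
 \B(Y)=\K\Id_Y\oplus\Kc(Y).
\]
The $\tau$-closure of $\Kc(Y)$ is a linear subspace between $\Kc(Y)$ and $\B(Y)$. It therefore equals $\B(Y)$ if $Y$ has CAP, and equals $\Kc(Y)$ otherwise. By Lemma~\ref{lem:bidual}, the quotient $\Kc(Y)^{**}/\Kc(Y)$ has dimension one in the first case and is zero in the second. Adding a one-dimensional summand does not change this quotient, so the same holds for $\B(Y)^{**}/\B(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The space $\XX$ contains the spaces $\ell_\infty^n$ uniformly. By Proposition~\ref{prop:sz}, it has a closed subspace $X$ without CAP, which is necessarily infinite-dimensional. By Theorem~\ref{thm:dichotomy}, $\B(X)$ is reflexive. So are its subspace $\Kc(X)$ and its predual $X\tens X^*$.
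\end{proof}

\subsection{Norm attainment}
The following corollary answers \eqref{q:three}. It shows that the norm attainment criterion in Holub's theorem also needs an approximation hypothesis.

\begin{corollary}\label{cor:norm}
There are separable Banach spaces $E$ and $F$ such that $\B(E,F)$ is reflexive and some operator from $E$ to $F$ does not attain its norm.
\end{corollary}
\begin{proof}
Let $F$ be the space $X$ of Theorem~\ref{thm:main}, and let $(\phi_n)$ be a sequence in the unit ball of $X^*$ that separates points. Let $E$ be $X$ with the equivalent norm $\norm x+\sum_n2^{-n}\abs{\phi_n(x)}$. Then $\B(E,F)$ is isomorphic to $\B(X)$, hence reflexive. Evaluating on a normalized weakly null sequence shows that the identity from $E$ to $F$ has norm one. It strictly decreases the norm of every nonzero vector.
\end{proof}

\begin{remark}
Reflexivity cannot be improved to superreflexivity in Theorem~\ref{thm:main}. If an infinite-dimensional space $X$ contains the spaces $\ell_1^n$ uniformly, then so does $\B(X)$. Otherwise $X$ contains uniformly complemented copies of the spaces $\ell_2^n$ \cite{Pisier}, and the diagonal operators on these copies give uniform copies of $\ell_\infty^n$ in $\B(X)$. We do not know whether the space $X$ itself can be chosen superreflexive.
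\end{remark}

\end{document}
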